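\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{mainthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\dd}{\mathrm d}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Div}{div}

\title{The optimal Meyers exponent in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the exact gradient integrability of minimizers of $p$-energies with measurable coefficients. The exponent depends only on $p$ and on the contrast of the coefficient. For quadratic energies it is $2K/(K-1)$ in every dimension, as conjectured by Iwaniec and Sbordone. The proof rests on one integral inequality, obtained from a vector-valued obstacle problem. The same inequality shows that the Beurling--Ahlfors transform has $L^q$-norm $\max\{q-1,1/(q-1)\}$, and gives the sharp Sobolev exponents of quasiregular maps in even dimensions.
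\end{abstract}

\maketitle

\section{Introduction}

We determine how integrable the gradient of a local minimizer of
$$
\mathcal F(u)=\int_\Omega \varphi(x,|\nabla u|)\,dx
$$
must be when $\varphi$ has $p$-growth and is only measurable in $x$. Here $\Omega\subset\R^n$ is open, $n\ge2$, and $u$ takes values in $\R^N$, $N\ge1$. Such minimizers have the \emph{Meyers property}: $\nabla u\in L^s_\loc$ for some $s>p$, see \cite{Mey63,GG82}. Balci, Diening and Surnachev \cite{BDS23}, continuing \cite{Zhi95,FMM04,BDS20}, showed that this property can be lost altogether when the ratio of two phases of the integrand is unbounded in $|\nabla u|$. We answer the question that lies between these two facts: which exponent $s$ does a given ratio guarantee?

To our knowledge the answer was known only for $p=n=2$. For a symmetric coefficient with eigenvalues in $[1/K,K]$, the critical exponent in the plane is $2K/(K-1)$. This follows from Astala's area distortion theorem \cite{Ast94}, see Leonetti and Nesi \cite{LN97}. Faraco \cite{Far03} proved that it is critical for scalar coefficients too, see also \cite{AFS08}. Petermichl and Volberg \cite{PV02} reached the dual endpoint $2K/(K+1)$ for very weak solutions. These upper estimates use quasiconformal maps of the plane. For $n\ge3$, Iwaniec and Sbordone \cite{IS01} obtained the exponent $2+c/(K-1)$ with $c=2/7$, and the conjectured value is $c=2$. The recent account \cite[Section~1.1]{Gue26} lists this as open.

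The problem is tied to singular integrals. Put $q^*=\max\{q,q/(q-1)\}$. Iwaniec \cite{Iwa82} conjectured that the Beurling--Ahlfors transform has norm $q^*-1$ on $L^q(\mathbb C)$. Iwaniec and Martin \cite{IM93,IM01} made the same conjecture for its analogue on differential forms in $\R^n$. The best upper bounds known to us are $1.575(q^*-1)$ in the plane \cite{BJ08} and larger multiples of $q^*-1$ in higher dimensions \cite{Hyt11}. The planar conjecture follows from a conjectured integral inequality for a function introduced by \v Sver\'ak, see Baernstein and Montgomery-Smith \cite{BM99}. A related inequality for quasiconformal maps was proved in \cite{AIPS12}.

We prove the inequality for \v Sver\'ak's function, in every dimension. The idea of replacing the Calder\'on--Zygmund decomposition by an obstacle problem is due to Ouyang, Spector and Stockdale \cite{OSS26}, who used it to bound the weak $(1,1)$ norm of the Riesz transform. Our Lemma~\ref{L:obstacle} is a vector-valued second order version of their decomposition. For nonnegative scalar data it is partial balayage \cite{GS94}. Two observations are added here. First, this decomposition gives exactly the conjectured inequality. Second, rescaling the gradient and the flux independently turns the inequality into a sharp tool for every growth exponent $p$.

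\subsection{Models}

We treat three models.
\begin{itemize}
\item \emph{The $p$-energy.} Let $1<p<\infty$ and $0<\lambda<\Lambda<\infty$. The integrand is measurable in $x$ and $C^1$ in $t$, with $\varphi(x,0)=0$ and
\begin{equation}\label{penergy}
\lambda t^{p-1}\le \varphi'(x,t)\le \Lambda t^{p-1}.
\end{equation}
We denote by $r=r(p,\Lambda/\lambda)$ the unique solution in $(p,\infty)$ of
\begin{equation}\label{rdef}
\Big(\frac{r}{r-p}\Big)^{p}\Big(\frac{r-p+1}{r-1}\Big)^{p-2}=\frac\Lambda\lambda .
\end{equation}
\item \emph{The quadratic energy.} Let $K>1$ and let $A(x)$ be a measurable symmetric operator on $\R^{N\times n}$ with eigenvalues in $[1/K,K]$. Minimizers of $\int A\nabla u\cdot\nabla u\,dx$ satisfy $\Div\sigma=0$ with $\sigma=A\nabla u$. Since $(A-K)(A-K^{-1})\le0$, for $\xi=\nabla u$ we have
\begin{equation}\label{Kcone}
|\xi|^2+|\sigma|^2\le (K+K^{-1})\,\xi\cdot\sigma .
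\end{equation}
Only \eqref{Kcone} will be used, so nonlinear and nonsymmetric equations satisfying it are included.
\item \emph{Quasiregular maps.} A map $F\in W^{1,1}_\loc(\Omega;\R^n)$ is weakly $K$-quasiregular if $|DF|^n\le K\det DF$ a.e., with the operator norm on the left.
\end{itemize}

\subsection{Main results}

We write $L^{r,\infty}$ for weak $L^r$.

\begin{mainthm}[$p$-energy]\label{T1}
Assume \eqref{penergy} and define $r$ by \eqref{rdef}. Every local minimizer $u\in W^{1,p}_\loc(\Omega;\R^N)$ of $\mathcal F$ has $\nabla u\in L^{r,\infty}_\loc(\Omega)$. For every ball with $2B\Subset\Omega$,
\begin{equation}\label{weakest}
\sup_{t>0}\,t^r\,\frac{|B\cap\{|\nabla u|>t\}|}{|B|}\le C(n,N,p,\Lambda/\lambda)\Big(\frac1{|B|}\int_{2B}|\nabla u|^p\,dx\Big)^{r/p}.
\end{equation}
For all $n,p,\lambda,\Lambda$ there are a measurable weight $\lambda\le a\le\Lambda$ and a scalar local minimizer of $\int a(x)|\nabla u|^p\,dx$ with $\nabla u\notin L^r_\loc$.
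\end{mainthm}

\begin{mainthm}[quadratic energy]\label{T2}
Let $u\in W^{1,2K/(K+1)}_\loc(\Omega;\R^N)$. Let $\Div\sigma=0$ in the sense of distributions, and let \eqref{Kcone} hold a.e.\ with $\xi=\nabla u$. Then
$$
\nabla u\in L^{\frac{2K}{K-1},\infty}_\loc(\Omega).
$$
Both exponents are optimal in every dimension, already for linear scalar equations.
\end{mainthm}

\begin{mainthm}[quasiregular maps]\label{T3}
Let $n$ be even and $K>1$. If $F\in W^{1,nK/(K+1)}_\loc$ is weakly $K$-quasiregular, then $DF\in L^{nK/(K-1),\infty}_\loc$. Both exponents are optimal.
\end{mainthm}

These are the exponents conjectured in \cite{IM01}. Theorems~\ref{T1}--\ref{T3} follow from the conditional Theorems~\ref{T:above} and~\ref{T:below}. Their hypotheses are checked in Section~\ref{S:models}, and the examples are in Section~\ref{S:lack}.

\begin{mainthm}[singular integrals]\label{T4}
Let $V,W$ be finite-dimensional Euclidean spaces. Let $P(\zeta):V\to W$ be a linear map whose entries are quadratic forms in $\zeta\in\R^n$, with $|P(\zeta)v|\le|\zeta|^2|v|$. Then the Fourier multiplier $T$ with symbol $P(\zeta)/|\zeta|^2$ satisfies
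$$
\|Tf\|_q\le (q^*-1)\|f\|_q,\qquad 1<q<\infty .
$$
In particular, the Beurling--Ahlfors transform has norm $q^*-1$, both in the plane and on differential forms in $\R^n$.
\end{mainthm}

The lower bounds in the last sentence are due to Lehto \cite{Leh65} and to Iwaniec and Martin \cite{IM93}. The upper bound follows from Theorem~\ref{T:main}.

\subsection{Outline}

Section~\ref{S:def} fixes the notation. Section~\ref{S:frame} contains the main inequality, the proof of Theorem~\ref{T4} and the statements of the conditional results. These are proved in Section~\ref{S:proof} and applied to the models in Section~\ref{S:models}. Section~\ref{S:lack} shows that the exponents cannot be improved. Section~\ref{S:comp} compares our argument with \cite{BDS23}.

\section{Definitions and auxiliary results}\label{S:def}

We work on the torus $\TT=\R^n/\mathbb Z^n$ and write $\av{f}=\int_\TT f\,dx$.

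\subsection{Multipliers}

An operator $T$ as in Theorem~\ref{T4} will be called \emph{admissible}. On $\TT$ we set its symbol equal to zero at $\zeta=0$. Write $P(\zeta)=\sum P_{ij}\zeta_i\zeta_j$ and $P(\partial)=\sum P_{ij}\partial_i\partial_j$. For $w\in W^{2,2}(\TT;V)$ and $f\in L^2(\TT;V)$, Fourier series give
\begin{equation}\label{Tprop}
T(\Delta w)=P(\partial)w,\qquad \av{Tf}=0,\qquad \av{|Tf|^2}\le\av{|f|^2}-|\av f|^2 .
\end{equation}
By Calder\'on--Zygmund theory $T$ is bounded on $L^q$ for $1<q<\infty$. The adjoint of $T$ is admissible.

The planar Beurling--Ahlfors transform has symbol $\bar\zeta^2/|\zeta|^2$. It is admissible with $V=W=\mathbb C=\R^2$. On differential forms the transform is
$$
\cH=(\dd\dd^*-\dd^*\dd)(-\Delta)^{-1},
$$
where $-\Delta=\dd\dd^*+\dd^*\dd$ acts on each coefficient separately. Its symbol is $2\Pi(\zeta)-I$, where $\Pi(\zeta)$ is the orthogonal projection onto the forms $\zeta\wedge\omega$. The entries of $|\zeta|^2\Pi(\zeta)$ are quadratic forms, so $\cH$ is admissible.

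\subsection{\v Sver\'ak's function}

For $a,b\ge0$ let
$$
L(a,b)=\begin{cases}a^2-b^2&\text{if } a+b\le1,\\ 2a-1&\text{if } a+b\ge1.\end{cases}
$$
This function is Lipschitz, $|L(a,b)|\le3\min\{a+b,(a+b)^2\}$, and $L(a,0)\ge0$. The first expression minus the second is $(1-a)^2-b^2$. Hence
\begin{equation}\label{Llow}
L(a,b)\ge 2a-1\ \text{ always},\qquad L(a,b)\ge a^2-b^2\ \text{ if } a\le1 .
\end{equation}
Let $1<q<2$. Splitting the integral at $t=a+b$ gives the identity of \cite{BM99},
\begin{equation}\label{BMid}
\int_0^\infty t^{q-1}L\Big(\frac at,\frac bt\Big)dt=\frac2{q(2-q)}\Big(\frac a{q-1}-b\Big)(a+b)^{q-1}.
\end{equation}
We also use Burkholder's elementary inequality \cite{Bur88}: for $a,b\ge0$ and $1<q<2$,
\begin{equation}\label{Burk}
b^q-\Big(\frac a{q-1}\Big)^q\le q^{2-q}\Big(b-\frac a{q-1}\Big)(a+b)^{q-1}.
\end{equation}

\subsection{Pairs}

Fix $1\le l\le n-1$ and let $\cV$ be the space of $\R^N$-valued $l$-covectors. A \emph{pair} is a couple $z=(\xi,\sigma)$ of locally integrable $\cV$-valued fields with $\dd\xi=0$ and $\dd^*\sigma=0$. For $l=1$ this says that $\xi$ is locally a gradient and $\sigma$ is solenoidal. Other values of $l$ are needed only for Theorem~\ref{T3}. For a pair on $\TT$ with mean zero we have $\cH\xi=\xi$ and $\cH\sigma=-\sigma$, that is,
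\begin{equation}\label{Hpair}
\cH(\xi\pm\sigma)=\xi\mp\sigma .
\end{equation}
Given $p\in(1,\infty)$ and $\tau\ge0$, we put
$$
\rho(z)=\max\{|\xi|,|\sigma|^{1/(p-1)}\},\qquad \tau\circ z=(\tau\xi,\tau^{p-1}\sigma),\qquad \kappa=\frac n{n-1}.
$$
Thus $\rho(\tau\circ z)=\tau\rho(z)$.

\begin{lemma}\label{L:loc}
Let $B'\Subset B\subset(-\frac12,\frac12)^n$ be balls. Let $z$ be a pair on $B$ with $\rho(z)\in L^q(B)$, where $q>\max\{1,p-1\}$. There are a function $\eta$ with $\mathbf 1_{B'}\le\eta\le\mathbf 1_B$ and a field $e=(e_1,e_2)$ on $\TT$ such that $\eta\circ z-e$ is a pair on $\TT$ with mean zero, and
$$
\|\rho(e)\|_{L^{\kappa q}(\TT)}\le C\|\rho(z)\|_{L^q(B)} .
$$
\end{lemma}

\begin{proof}
Take a smooth cut-off function $\chi$ and let $\eta=\chi^{p'}$. Both $\eta$ and $\eta^{p-1}=\chi^p$ are $C^1$. Define
$$
e_1=\av{\eta\xi}+\dd^*(-\Delta)^{-1}\dd(\eta\xi),\qquad
e_2=\av{\eta^{p-1}\sigma}+\dd(-\Delta)^{-1}\dd^*(\eta^{p-1}\sigma).
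$$
By the Hodge decomposition, $\eta\circ z-e$ is a pair with mean zero. Since $\dd\xi=0$ and $\dd^*\sigma=0$, we have $|\dd(\eta\xi)|\le C|\xi|$ and $|\dd^*(\eta^{p-1}\sigma)|\le C|\sigma|$. The Calder\'on--Zygmund estimate bounds $e_1$ in $W^{1,q}$ and $e_2$ in $W^{1,q/(p-1)}$. It remains to use the embedding $W^{1,s}(\TT)\subset L^{\kappa s}(\TT)$, valid for all $s\ge1$.
\end{proof}

\section{General framework}\label{S:frame}

\subsection{Competitor functions}

We replace a given field by a bounded one, changing it only by a Laplacian.

\begin{lemma}\label{L:obstacle}
Let $f\in L^2(\TT;V)$ and $|\av f|<1$. There is $w\in W^{2,2}(\TT;V)$ such that $\mu=f+\Delta w$ and $E=\{w\ne0\}$ have the following properties.
\begin{itemize}
\item[(a)] $|\mu|\le1$ a.e.\ in $\TT$, and $|\mu|=1$ a.e.\ in $E$.
\item[(b)] $\nabla^2w=0$ a.e.\ in $\TT\setminus E$.
\item[(c)] $|E|\le\int_E|f|\,dx$.
\end{itemize}
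\end{lemma}

\begin{proof}
On $W^{1,2}(\TT;V)$ consider the continuous convex functional
$$
J(w)=\big\langle \tfrac12|\nabla w|^2+|w|-f\cdot w\big\rangle .
$$
By the inequalities of Jensen and Poincar\'e,
$$
J(w)\ge\tfrac12\|\nabla w\|_2^2-C\|f\|_2\|\nabla w\|_2+(1-|\av f|)\,|\av w| .
$$
So $J$ is coercive and has a minimizer $w$.

Compare $w$ with $w+t\psi$, use $|w+t\psi|\le|w|+t|\psi|$, and let $t\downarrow0$. This gives $\av{f\cdot\psi-\nabla w\cdot\nabla\psi}\le\av{|\psi|}$ for all $\psi\in W^{1,2}$. Hence there is $\mu\in L^\infty$ with $|\mu|\le1$ and
\begin{equation}\label{EL}
\av{\mu\cdot\psi}=\av{f\cdot\psi}-\av{\nabla w\cdot\nabla\psi}\qquad\text{for all }\psi\in W^{1,2}(\TT;V).
\end{equation}
Thus $\Delta w=\mu-f\in L^2$ and $w\in W^{2,2}$.

The function $t\mapsto J(tw)$ is minimal at $t=1$, so $\av{|w|}=\av{f\cdot w-|\nabla w|^2}=\av{\mu\cdot w}$. As $|\mu|\le1$, this forces $\mu=w/|w|$ a.e.\ in $E$. This proves (a).

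The gradient of a Sobolev function vanishes a.e.\ on its zero set. Applying this to $w$ and then to $\nabla w$ proves (b).

Finally take $\psi=w/\sqrt{\varepsilon^2+|w|^2}$ in \eqref{EL}. The map $v\mapsto v/\sqrt{\varepsilon^2+|v|^2}$ is the gradient of a smooth convex function, so $\nabla w\cdot\nabla\psi\ge0$ a.e. Also $|\psi|\le\mathbf 1_E$. Therefore
$$
\int_E\frac{|w|}{\sqrt{\varepsilon^2+|w|^2}}\,dx=\av{\mu\cdot\psi}\le\av{f\cdot\psi}\le\int_E|f|\,dx .
$$
Letting $\varepsilon\to0$ proves (c).
\end{proof}

\subsection{The main inequality}

\begin{theorem}\label{T:main}
Let $T$ be admissible, $q>1$, $f\in L^q(\TT;V)$ and $g_0\in W$. Put $f_0=\av f$ and $g=g_0+Tf$. Then
\begin{equation}\label{main}
\av{L(|f|,|g|)}\ge L(|f_0|,|g_0|).
\end{equation}
\end{theorem}

\begin{proof}
Since $L$ is Lipschitz and $T$ is bounded on $L^q$, we may assume $f\in L^2$. If $|f_0|+|g_0|\ge1$, then \eqref{Llow} gives
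$$
\av{L(|f|,|g|)}\ge2\av{|f|}-1\ge2|f_0|-1=L(|f_0|,|g_0|).
$$

Let $|f_0|+|g_0|<1$, and take $w,\mu,E$ from Lemma~\ref{L:obstacle}. By \eqref{Tprop} we have $g_0+T\mu=g+P(\partial)w$. So by (b), almost everywhere outside $E$,
$$
\mu=f\qquad\text{and}\qquad g_0+T\mu=g .
$$
Using \eqref{Tprop}, the identity $\av\mu=f_0$ and (a), we get
\begin{align*}
\int_{\TT\setminus E}|g|^2\,dx\le\av{|g_0+T\mu|^2}&\le|g_0|^2-|f_0|^2+\av{|\mu|^2}\\
&=|g_0|^2-|f_0|^2+|E|+\int_{\TT\setminus E}|f|^2\,dx .
\end{align*}
Outside $E$ we have $|f|=|\mu|\le1$, so the second inequality in \eqref{Llow} applies there. On $E$ we use the first one and (c). This yields
\begin{align*}
\av{L(|f|,|g|)}&\ge\int_{\TT\setminus E}(|f|^2-|g|^2)\,dx+\int_E(2|f|-1)\,dx\\
&\ge\big(|f_0|^2-|g_0|^2-|E|\big)+|E|=L(|f_0|,|g_0|).\qedhere
\end{align*}
\end{proof}

In the plane we may take $f=\partial_z\phi$ and $g=\partial_{\bar z}\phi$, where $\phi$ is the sum of a linear map and a smooth periodic one. Then \eqref{main} says that $L(|\partial_z\phi|,|\partial_{\bar z}\phi|)$ is a quasiconvex integrand. This settles the conjecture discussed in \cite{BM99}.

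\begin{proof}[Proof of Theorem~\ref{T4}]
We begin on $\TT$, with $1<q<2$. Theorem~\ref{T:main} with $g_0=0$ gives $\av{L(|f|/t,|Tf|/t)}\ge0$ for all $t>0$. Multiply by $t^{q-1}$ and integrate in $t$. The bound on $|L|$ justifies Fubini's theorem, and \eqref{BMid} gives
$$
\Big\langle\Big(|Tf|-\frac{|f|}{q-1}\Big)(|f|+|Tf|)^{q-1}\Big\rangle\le0 .
$$
By \eqref{Burk}, $\|Tf\|_q\le(q-1)^{-1}\|f\|_q$. The case $q=2$ is \eqref{Tprop}, and $q>2$ follows by duality.

Now let $w\in C_c^\infty(\R^n;V)$. After a dilation it is supported in the unit cube, so $\|P(\partial)w\|_q\le(q^*-1)\|\Delta w\|_q$. The functions $\Delta w$ are dense in $L^q(\R^n;V)$, because harmonic functions in $L^{q'}(\R^n)$ vanish. This proves the bound on $\R^n$.
\end{proof}

\subsection{Main assumption and conditional results}

Fix $p\in(1,\infty)$. For $z=(\xi,\sigma)\in\cV\times\cV$ and $t>0$ put
\begin{equation}\label{fg}
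f=\frac12\Big(\frac\xi t+\frac\sigma{t^{p-1}}\Big),\quad g=\frac12\Big(\frac\xi t-\frac\sigma{t^{p-1}}\Big),\quad s=|f|+|g|,\quad\delta=|f|-|g|.
\end{equation}
Then $t^p\delta s=\xi\cdot\sigma$. Define
\begin{equation}\label{mdef}
\begin{aligned}
m_t(z)=\xi\cdot\sigma-t^pL(|f|,|g|)&=t^p(\delta-1)(s-1)_+\\
&=\big(\xi\cdot\sigma+t^p-|t^{p-1}\xi+t\sigma|\big)\mathbf 1_{\{s>1\}} .
\end{aligned}
\end{equation}
The number $s$ lies between the maximum and the sum of $|\xi|/t$ and $|\sigma|/t^{p-1}$. Hence
\begin{equation}\label{srange}
s>1\ \text{ if } t<\rho(z),\qquad s\le1\ \text{ if } t\ge C(p)\rho(z).
\end{equation}
In particular $|m_t(z)|\le C\rho(z)^p$.

\begin{corollary}\label{C:m}
Let $z$ be a pair on $\TT$ with mean zero and $\rho(z)\in L^p(\TT)$. Then $\av{m_t(z)}\le0$ for all $t>0$.
\end{corollary}

\begin{proof}
We have $\xi\in L^p$ and $\sigma\in L^{p'}$, so mollification shows that $\av{\xi\cdot\sigma}=0$. The fields $\xi/t$ and $\sigma/t^{p-1}$ form a pair, so $g=\cH f$ by \eqref{Hpair}. Apply Theorem~\ref{T:main} to the first expression in \eqref{mdef}.
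\end{proof}

The structure of an equation enters only through the set $\cC\subset\cV\times\cV$ in which the pair takes its values.

\begin{assumption}[with $1<p<r<\infty$]\label{Ass}
There is $c_0>0$ such that every $z=(\xi,\sigma)\in\cC$ satisfies $\tau\circ z\in\cC$ for $0\le\tau\le1$, as well as
\begin{equation}\label{ass}
\xi\cdot\sigma\ge c_0\rho(z)^p,\qquad \int_0^h t^{r-p-1}m_t(z)\,dt\ge0\quad\text{for all }h>0 .
\end{equation}
\end{assumption}

\begin{theorem}\label{T:above}
Under Assumption~\ref{Ass}, let $z$ be a pair on $\Omega$ with values in $\cC$ and $\rho(z)\in L^p_\loc(\Omega)$. Then \eqref{weakest} holds with $\rho(z)$ in place of $|\nabla u|$, and with a constant depending only on $n,N,p,r,c_0$.
\end{theorem}

\begin{theorem}\label{T:below}
Let $(\xi,\sigma)$ be a pair on $\Omega$ that satisfies \eqref{Kcone} a.e. If $\xi\in L^{2K/(K+1)}_\loc(\Omega)$, then $\xi,\sigma\in L^2_\loc(\Omega)$.
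\end{theorem}

\section{Higher integrability of pairs}\label{S:proof}

\subsection{Above the natural exponent}

Let Assumption~\ref{Ass} hold. For $0<\beta\le r-p$ and $h>0$ put
$$
U(z)=\int_0^ht^{\beta-1}m_t(z)\,dt .
$$
Let $\theta=\min\{1,p-1\}$, and choose $c_1\in(0,1)$ with $c_1+c_1^{p-1}\le c_0/2$.

\begin{lemma}\label{L:U}
Write $\rho=\rho(z)$ and $\varepsilon=\rho(e)$. The following hold with constants independent of $h$.
\begin{itemize}
\item[(a)] If $z\in\cC$ and $\beta=r-p$, then $U(z)\ge c\,h^r\,\mathbf 1_{\{c_1\rho\ge h\}}$.
\item[(b)] If $z\in\cC$ and $\beta<r-p$, then $U(z)\ge c\,\rho^p\min\{\rho,h\}^\beta$.
\item[(c)] For all $z,e\in\cV\times\cV$,
$$
|U(z)-U(z-e)|\le C\big(\varepsilon^\theta\rho^{p-\theta}\min\{\rho,h\}^\beta+\varepsilon^{p+\beta}\big).
$$
\end{itemize}
\end{lemma}

\begin{proof}
Let $z\in\cC$, $\beta_*=r-p$ and $Z(h)=\int_0^ht^{\beta_*-1}m_t(z)\,dt$. By assumption $Z\ge0$. For $t\le c_1\rho$, the last expression in \eqref{mdef} and \eqref{srange} give
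$$
m_t(z)\ge c_0\rho^p-t^{p-1}\rho-t\rho^{p-1}\ge\tfrac12c_0\rho^p .
$$
So $Z(t)\ge c\rho^pt^{\beta_*}$ for $t\le c_1\rho$. This proves (a). For $\beta<\beta_*$, integration by parts gives
$$
U(z)=h^{\beta-\beta_*}Z(h)+(\beta_*-\beta)\int_0^ht^{\beta-\beta_*-1}Z(t)\,dt .
$$
Keeping only the integral over $t\le\min\{c_1\rho,h\}$ proves (b).

For (c), let $R=\max\{\rho,\varepsilon\}$. On the segment from $z$ to $z-e$ we have $\rho(\cdot)\le CR$. By \eqref{srange}, $m_t$ vanishes on this segment if $t\ge C'R$. For smaller $t$, the function $m_t$ is locally Lipschitz. Where it is nonzero it is given by the last expression in \eqref{mdef}. Hence
$$
|m_t(z)-m_t(z-e)|\le C(R^{p-1}\varepsilon+R\,\varepsilon^{p-1})\le C\varepsilon^\theta R^{p-\theta}.
$$
Integrate over $t\le\min\{h,C'R\}$ and distinguish the cases $R=\rho$ and $R=\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:above}]
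After a translation and a dilation, $B$ is centered at the origin and has radius $1/5$. Take balls $B\subset B'\Subset B''\subset2B$ and suppose that $\rho(z)\in L^q(B'')$ for some $q\ge p$. Let $\eta$ and $e$ be given by Lemma~\ref{L:loc}. Write $\rho=\eta\rho(z)$ and $\varepsilon=\rho(e)$.

Corollary~\ref{C:m} and Fubini's theorem give $\av{U(\eta\circ z-e)}\le0$. So Lemma~\ref{L:U}(c) yields
\begin{equation}\label{Uest}
\av{U(\eta\circ z)}\le C\big\langle\varepsilon^\theta\rho^{p-\theta}\min\{\rho,h\}^\beta+\varepsilon^{p+\beta}\big\rangle .
\end{equation}
Note that $\eta\circ z$ has values in $\cC$.

First let $\beta<r-p$. For every $\gamma\in(0,1)$, the integrand on the right is at most $\gamma^\theta\rho^p\min\{\rho,h\}^\beta+C_\gamma\varepsilon^{p+\beta}$. The first term is integrable, since $\rho\in L^p$. For small $\gamma$ it can be absorbed by Lemma~\ref{L:U}(b). Letting $h\to\infty$ we obtain
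\begin{equation}\label{subcrit}
\|\rho\|_{p+\beta}\le C\|\varepsilon\|_{p+\beta},\qquad 0<\beta<r-p .
\end{equation}
By Lemma~\ref{L:loc}, this improves the integrability from $L^q(B'')$ to $L^{q_1}(B')$ for any $q_1<r$ with $q_1\le\kappa q$. After finitely many steps on shrinking balls we reach an exponent $q$ with $\kappa q>r$.

Apply the construction once more, with this $q$ and $B'=B$. Then $\|\varepsilon\|_{\kappa q}\le C\|\rho(z)\|_{L^p(2B)}$. Take $\beta=r-p$ in \eqref{Uest}. Lemma~\ref{L:U}(a) and H\"older's inequality give
$$
h^r|\{c_1\rho\ge h\}|\le C\av{\varepsilon^\theta\rho^{r-\theta}+\varepsilon^r}\le C\|\varepsilon\|_{\kappa q}^\theta\|\rho\|_{q_2}^{r-\theta}+C\|\varepsilon\|_{\kappa q}^r ,
$$
where $q_2=(r-\theta)/(1-\theta/(\kappa q))$. Since $\kappa q>r$, we have $q_2<r$. So \eqref{subcrit} gives $\|\rho\|_{q_2}\le C\|\varepsilon\|_{\kappa q}$, and the claim follows.
\end{proof}

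\subsection{Below the natural exponent}

Here $p=2$. Let $k=(K-1)/(K+1)$, so that $2K/(K+1)=1+k$. Condition \eqref{Kcone} is equivalent to
\begin{equation}\label{kcone}
|\xi-\sigma|\le k|\xi+\sigma| .
\end{equation}
It implies $|\xi|/K\le|\sigma|\le K|\xi|$.

\begin{lemma}\label{L:Liouville}
If $g\in L^{1+k}(\TT;\cV)$ and $|g|\le k|\cH g|$ a.e., then $g=0$.
\end{lemma}

\begin{proof}
Let $a=|g|$, $b=|\cH g|$ and $s=a+b$. Then $b-a\ge s/K$. Theorem~\ref{T:main} gives
$$
0\le t^2\av{L(a/t,b/t)}=\big\langle t(s-t)_+-(b-a)\min\{s,t\}\big\rangle ,
$$
so $\av{s\min\{s,t\}}\le Kt\av{(s-t)_+}$. Put
$$
G(t)=\big\langle s\min\{s,t\}+t(s-t)_+\big\rangle .
$$
Then $G'(t)=2\av{(s-t)_+}$, and therefore $G\le\frac{K+1}2\,tG'$. Since $2/(K+1)=1-k$, the function $t^{k-1}G(t)$ is nondecreasing.

On the other hand, $t^{k-1}G(t)\le2\av{t^{k-1}s\min\{s,t\}}$. The last integrand is at most $s^{1+k}$ and tends to zero pointwise as $t\to\infty$. Hence $G\equiv0$ and $s=0$.
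\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:below}]
Suppose that $\xi\in L^q_\loc$ with $1+k\le q<2$, and let $q_1=\min\{\kappa q,2\}$. It suffices to show that $\xi\in L^{q_1}_\loc$, since we can then iterate.

After a translation and a dilation, apply Lemma~\ref{L:loc}. Let $(\tilde\xi,\tilde\sigma)=\eta\circ z-e$ and $g=\tilde\xi-\tilde\sigma$. Then $\cH g=\tilde\xi+\tilde\sigma$, and \eqref{kcone} gives $|g|\le k|\cH g|+4\rho(e)$. So we can write
$$
g=M\cH g+\psi,
$$
where $M(x)$ is a measurable linear map of norm at most $k$, and $|\psi|\le4\rho(e)\in L^{q_1}$.

By the bound on $\TT$ in the proof of Theorem~\ref{T4}, the norm of $M\cH$ on $L^{q_1}$ is at most $k/(q_1-1)<1$. Hence there is $g_1\in L^{q_1}$ with $g_1=M\cH g_1+\psi$. Lemma~\ref{L:Liouville} applies to $g-g_1$ and gives $g=g_1$. Thus $g$ and $\cH g$ lie in $L^{q_1}$, and so does $\eta\xi$.
\end{proof}

\section{Models}\label{S:models}

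\subsection{The $p$-energy}

For $r>p$ write $\beta=r-p$ and
\begin{equation}\label{theta}
\theta_1=\frac{\beta(\beta+1)}{r(r-1)}=\frac{\beta}{\beta+p-1}\cdot\frac{\beta+1}{\beta+p},\qquad
\theta_2=\frac{\beta(r-1)}{(\beta+1)r}=\frac\beta{\beta+1}\cdot\frac{\beta+p-1}{\beta+p}.
\end{equation}
Both increase from $0$ to $1$ as $\beta$ runs over $(0,\infty)$. The left side of \eqref{rdef} equals $\theta_1^{-1}\theta_2^{1-p}$, so \eqref{rdef} has exactly one solution. Multiplying $\varphi$ by a constant, we may assume that
\begin{equation}\label{normal}
\lambda=\theta_1<1<\Lambda=\theta_2^{1-p}.
\end{equation}

\begin{proposition}\label{P:iso}
Under \eqref{normal}, the set $\cC=\{(\xi,a|\xi|^{p-2}\xi):\ \lambda\le a\le\Lambda\}$ satisfies Assumption~\ref{Ass}.
\end{proposition}

\begin{proof}
Only the second condition in \eqref{ass} needs proof. Let $X=|\xi|>0$ and $Y=|\sigma|^{1/(p-1)}=a^{1/(p-1)}X$. Since $\xi$ and $\sigma$ point in the same direction, $s$ and $\delta$ in \eqref{fg} are the larger and the smaller of $X/t$ and $(Y/t)^{p-1}$. Thus
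$$
m_t(z)=(X-t)(Y^{p-1}-t^{p-1})\,\mathbf 1_{\{t<\max\{X,Y\}\}} .
$$
This is positive for $t<\min\{X,Y\}$ and nonpositive afterwards. So it is enough to check the condition for $h=\infty$. Direct integration gives
$$
\int_0^\infty t^{\beta-1}m_t(z)\,dt=
\begin{cases}
\dfrac{X^r(a-\theta_1)}{\beta(\beta+1)}&\text{if }Y\le X,\\[3mm]
\dfrac{(p-1)Y^{r-1}(X-\theta_2Y)}{\beta(r-1)}&\text{if }Y\ge X .
\end{cases}
$$
The first expression is nonnegative because $a\ge\theta_1$. The second is nonnegative because $a\le\theta_2^{1-p}$.
\end{proof}

A local minimizer satisfies $\Div\sigma=0$ with $\sigma=\varphi'(x,|\nabla u|)\nabla u/|\nabla u|$, where $\sigma=0$ if $\nabla u=0$. So $(\nabla u,\sigma)$ is a pair with values in $\cC$. Theorem~\ref{T:above} gives the estimate in Theorem~\ref{T1}.

\subsection{The quadratic energy}

\begin{proposition}\label{P:quad}
The set defined by \eqref{Kcone} satisfies Assumption~\ref{Ass} with $p=2$ and $r=2K/(K-1)$.
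\end{proposition}

\begin{proof}
Let $s$ and $\delta$ be the quantities in \eqref{fg} for $t=1$. Then $m_t=(\delta-t)(s-t)_+$, and $\delta\ge s/K$ by \eqref{kcone}. Again $m_t$ changes sign only once, from positive to nonpositive. For $\beta=2/(K-1)$ we have $\beta/(\beta+2)=1/K$, so
$$
\int_0^\infty t^{\beta-1}m_t\,dt=\frac{s^{\beta+1}}{\beta(\beta+1)}\Big(\delta-\frac sK\Big)\ge0 .
$$
The other conditions are immediate.
\end{proof}

Theorem~\ref{T:below} followed by Theorem~\ref{T:above} gives the next statement. For $l=1$ it is the positive part of Theorem~\ref{T2}.

\begin{corollary}\label{C:quad}
A pair satisfying \eqref{Kcone} with $\xi\in L^{2K/(K+1)}_\loc$ belongs to $L^{2K/(K-1),\infty}_\loc$.
\end{corollary}

\subsection{Quasiregular maps}

We use the reduction of Iwaniec and Martin \cite{IM93}. Let $n=2l$ and let $F$ be as in Theorem~\ref{T3}. Fix a constant unit $l$-form $\omega$ and put
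$$
\xi=F^*\omega,\qquad \sigma=*^{-1}F^*(*\omega).
$$
Since $F\in W^{1,l}_\loc$, pullbacks of constant $l$-forms are closed, as one sees by mollifying $F$. So $(\xi,\sigma)$ is a pair. Moreover $|\xi|\le|DF|^l\in L^{2K/(K+1)}_\loc$.

Let $J=\det DF$. Where $J=0$ we have $DF=0$. Elsewhere let $M$ be the pullback by $DF(x)$ on $l$-covectors. For every $\omega'$,
$$
(M\omega'\cdot\sigma)\,dx=F^*(\omega'\wedge*\omega)=J\,(\omega'\cdot\omega)\,dx .
$$
Hence $\xi\cdot\sigma=J$ and $\sigma=J(MM^T)^{-1}\xi$.

The eigenvalues of $J(MM^T)^{-1}$ are $J/s_I^2=s_{I^c}^2/J$. Here $s_I$ is a product of $l$ singular values of $DF$, and $s_{I^c}$ is the product of the other $l$. Both $s_I^2$ and $s_{I^c}^2$ are at most $|DF|^n\le KJ$. So the eigenvalues lie in $[1/K,K]$, and \eqref{Kcone} holds. Finally $|DF|^n\le K\,\xi\cdot\sigma\le K^2|\xi|^2$. Corollary~\ref{C:quad} now gives the positive part of Theorem~\ref{T3}.

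\section{Optimality of the exponents}\label{S:lack}

\subsection{Radial examples}

For Theorem~\ref{T2} we recall the examples of Meyers \cite{Mey63} and Serrin \cite{Ser64}. Let $x'=(x_1,x_2)$. Let $A(x)$ have the eigenvalue $K$ in the direction $(x',0)$ and the eigenvalue $1/K$ on its orthogonal complement. The functions
$$
u_\pm=x_1|x'|^{-1\pm1/K}
$$
solve $\Div(A\nabla u)=0$ in the sense of distributions, and $|\nabla u_\pm|$ is comparable to $|x'|^{-1\pm1/K}$. Thus $u_+\in W^{1,2}_\loc$, but $\nabla u_+\notin L^{2K/(K-1)}_\loc$. Also $u_-\in W^{1,q}_\loc$ exactly for $q<2K/(K+1)$.

For Theorem~\ref{T3}, the maps $x|x|^{-1+1/K}$ and $x|x|^{-1-1/K}$ play the same roles. The second one is composed with a reflection.

\subsection{The $p$-energy}

We use a staircase laminate, following Faraco \cite{Far03} for $p=2$. Staircases for the $p$-Laplacian appear in the work of Colombo and Tione \cite{CT22}. It suffices to treat $n=2$ and $N=1$, since a planar weak solution is also a solution in $\R^n$, and hence a minimizer. We assume \eqref{normal}, take $\cC$ from Proposition~\ref{P:iso}, and write $\mathcal A(\xi)=|\xi|^{p-2}\xi$.

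Identify $(\xi,\sigma)$ with the matrix whose rows are $\xi$ and the rotation of $\sigma$ by a right angle. Changing only $\xi$, or only $\sigma$, is then a rank-one change. A \emph{laminate} is a probability measure obtained from a Dirac mass by finitely many splittings of atoms along rank-one segments, each preserving the barycenter.

We use the following form of \cite[Lemma~3.2]{MS03}. Let $\nu=\sum\nu_i\delta_{z_i}$ be a laminate with barycenter $z$, let $D$ be a disc, and let $\varepsilon>0$ be small. Then there are $\phi,\psi\in W^{1,\infty}_0(D)$ such that, for every $i$, the field $z+(\nabla\phi,\nabla^\perp\psi)$ is within $\varepsilon$ of $z_i$ on a set of measure $\nu_i|D|$.

\begin{lemma}\label{L:stair}
For all $\gamma,M>0$ there is $C$ with the following property. If $\xi\neq0$ and $\lambda+\gamma\le a\le\Lambda-\gamma$, then $(\xi,a\mathcal A(\xi))$ is the barycenter of a laminate $\nu$ whose atoms $(\xi',\sigma')$ lie in $\cC$, with
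$$
|\xi'|\le C|\xi|,\qquad\int|\xi'|^r\,d\nu\ge M|\xi|^r .
$$
\end{lemma}

\begin{proof}
By scaling we may assume $|\xi|=1$. Write $[s_1,s_2]=(s_1\xi,s_2\xi)$. Split $[1,a]$ between $[1,1]$ and one of $[1,\lambda]$, $[1,\Lambda]$. The atom $[1,1]$ receives mass at least $c(\gamma)>0$.

Fix $j_0$ with $\theta_1(1+1/j_0)^{p-1}<1$, and put $t_j=j/j_0$. For $j=j_0,j_0+1,\dots$ perform the two splittings
\begin{align*}
[t_j,t_j^{p-1}]&\ \longrightarrow\ [\theta_2t_j,t_j^{p-1}]\ \text{ and }\ [t_{j+1},t_j^{p-1}],\\
[t_{j+1},t_j^{p-1}]&\ \longrightarrow\ [t_{j+1},\theta_1t_{j+1}^{p-1}]\ \text{ and }\ [t_{j+1},t_{j+1}^{p-1}].
\end{align*}
The three resulting atoms lie in $\cC$, with coefficients $\Lambda$, $\lambda$ and $1$. The last one receives the fraction
$$
w_j=\frac{1-\theta_2}{1-\theta_2+1/j}\cdot\frac{(1+1/j)^{1-p}-\theta_1}{1-\theta_1}=1-\frac rj+O(j^{-2})
$$
of the mass. Here we used that, by \eqref{theta},
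$$
\frac1{1-\theta_2}+\frac{p-1}{1-\theta_1}=\frac{(\beta+1)r}{r+\beta}+\frac{r(r-1)}{r+\beta}=r .
$$
So the mass reaching step $j$ is at least $cj^{-r}$. This step leaves behind mass at least $cj^{-r-1}$, on atoms with $|\xi'|\ge cj$. Since $\sum1/j=\infty$, we can stop after a number of steps that depends only on $\gamma$, $M$ and the data.
\end{proof}

\begin{proof}[Proof of the optimality in Theorem~\ref{T1}]
Let $\Omega=(-1,1)^2$ and fix a disc $B\Subset\Omega$. Let $\mathcal X$ be the set of measurable $a:\Omega\to[\lambda,\Lambda]$, with the $L^1$ metric. It is complete. Let $u_a$ minimize $\int a|\nabla u|^p\,dx$ with boundary values $x_1$.

\emph{Stability.} Let $a_j\in\mathcal X$, and let $u_j$ be bounded in $W^{1,p}$ with boundary values $x_1$. Suppose that $\Div\sigma_j=0$ and $\sigma_j-a_j\mathcal A(\nabla u_j)\to0$ in $L^{p'}$. Testing with $u_{a_j}-u_j$ gives
$$
\int_\Omega a_j\big(\mathcal A(\nabla u_{a_j})-\mathcal A(\nabla u_j)\big)\cdot\nabla(u_{a_j}-u_j)\,dx\to0 .
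$$
By the usual monotonicity inequalities for $\mathcal A$, we get $\nabla(u_{a_j}-u_j)\to0$ in $L^p$. In particular, $a\mapsto\nabla u_a$ is continuous from $\mathcal X$ to $L^p$.

It follows that $\mathcal O=\{a:\nabla u_a\not\equiv0\text{ in }B\}$ is open. It contains the constants. By Fatou's lemma, the sets $\mathcal X_m=\{a:\int_B|\nabla u_a|^r\,dx\le m\}$ are closed. By Baire's theorem it suffices to show that no $\mathcal X_m$ has an interior point in $\mathcal O$.

\emph{Perturbation.} Coefficients with values in a compact subinterval of $(\lambda,\Lambda)$ are dense in $\mathcal O$. Let $a$ be one of them, and put $\xi=\nabla u_a$ and $\sigma=a\mathcal A(\xi)$. Choose $S\subset B$ of arbitrarily small positive measure on which $b\le|\xi|\le1/b$ for some $b>0$. Choose $M$ with $Mb^r|S|>4m$.

Let $j\ge2$. By the theorems of Lebesgue and Vitali, there are finitely many disjoint discs $D_i\subset B$ with centers $x_i\in S$, of total measure between $|S|/2$ and $2|S|$, such that
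$$
\int_{D_i}\big(|\xi-\xi(x_i)|^p+|\sigma-\sigma(x_i)|^{p'}\big)\,dx\le|D_i|/j .
$$
In each $D_i$, realize the laminate of Lemma~\ref{L:stair} with barycenter $(\xi(x_i),\sigma(x_i))$ by functions $\phi,\psi$, with accuracy at most $1/j$. Extend them by zero and put
$$
u_j=u_a+\phi,\qquad\sigma_j=\sigma+\nabla^\perp\psi .
$$
On $\bigcup D_i$ let $(\xi_j',a_j\mathcal A(\xi_j'))$ be the atom assigned to each point. Elsewhere let $a_j=a$. Then $a_j\in\mathcal X$ and $\|a_j-a\|_1\le2\Lambda|S|$.

The fields $\xi_j'$ are bounded uniformly in $j$. On $\bigcup D_i$ we have $\nabla u_j-\xi_j'\to0$ in $L^p$ and $\sigma_j-a_j\mathcal A(\xi_j')\to0$ in $L^{p'}$. Hence the stability statement applies, and $\nabla u_{a_j}-\xi_j'\to0$ in measure on $\bigcup D_i$. Since the $\xi_j'$ are uniformly bounded,
$$
\liminf_{j\to\infty}\int_B|\nabla u_{a_j}|^r\,dx\ge\liminf_{j\to\infty}\int_{\bigcup D_i}|\xi_j'|^r\,dx\ge\tfrac12Mb^r|S|>m .
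$$
So there are coefficients outside $\mathcal X_m$ arbitrarily close to $a$.
\end{proof}

\section{Comparison with the approach of \cite{BDS23}}\label{S:comp}

Both arguments work with a gradient and a solenoidal field. In \cite{BDS23} the two fields have disjoint supports, and the singularities come from the failure of the integration by parts formula for their product. Under \eqref{penergy} that formula holds. It is the identity $\av{\xi\cdot\sigma}=0$ in Corollary~\ref{C:m}, and Theorem~\ref{T:main} then limits how fast the energy can concentrate.

The two regimes fit together. By \eqref{rdef},
$$
r-p\sim p\,(p-1)^{\frac{2-p}p}\,(\lambda/\Lambda)^{1/p}\qquad\text{as }\Lambda/\lambda\to\infty .
$$
For the borderline double phase integrand $t^p\log^{-\beta}(e+t)+a(x)t^p\log^\alpha(e+t)$ of \cite{BDS23}, the contrast at level $t$ is of order $\log^{\alpha+\beta}t$. Formally, the total gain of integrability over all levels is then governed by $\int^\infty(\log t)^{-(\alpha+\beta)/p}\,dt/t$. This integral converges exactly when $\alpha+\beta>p$. That is the range in which \cite[Theorem~2]{BDS23} gives singular minimizers when no continuity of $a$ is required. This computation is only a consistency check.

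We do not obtain Theorem~\ref{T3} in odd dimensions, nor the sharp exponent for very weak solutions when $p\ne2$.

\end{document}
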